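\documentclass[10pt]{amsart}

\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
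\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Homotopy theory is not algebraic over the integers]{Homotopy theory is algebraic only rationally and one prime at a time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no functor, covariant or contravariant, embeds the homotopy theory of simply connected spaces fully faithfully in the homotopy theory of algebras over an operad in chain complexes or spectra. The same holds for homotopy coherent coalgebras and bialgebras, over any ground ring, and the failure already occurs for countable, highly connected spaces localized at one prime. Together with theorems of Quillen and of Bachmann and Burklund, this shows that the only localizations at ordinary homology which admit such a model are the rationalization and the completions. We also prove that no functor to affine stacks over the integers recovers every simply connected space as its space of integral points. The obstruction is an incompatibility between Galois descent and the relation that identifies a Steenrod operation with the $p$-th power.
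\end{abstract}

\maketitle

\section{Introduction}

A long-standing ambition of algebraic topology is to replace spaces by algebra without losing anything. There are two degrees of success. An algebraic invariant may \textit{determine} homotopy types, so that spaces with equivalent invariants are equivalent. Or it may be a \textit{fully faithful model}, from which maps, homotopies and all higher homotopies can be read off as well. In this paper we show that, if algebra means chain complexes with multilinear operations, the second kind of success is impossible over the integers.

Rationally and at a prime, fully faithful models exist. Quillen showed that simply connected rational spaces are equivalent to connected differential graded (dg) Lie algebras \cite{Q69}, and Sullivan gave a dual theory in finite type \cite{S77}. Mandell embedded nilpotent $p$-complete spaces of finite type in $E_\infty$-algebras over $\overline{\F}_p$ \cite{M01}. Bachmann and Burklund removed the finiteness hypothesis by passing to $E_\infty$-coalgebras \cite{BB24}. Building on work of Goerss \cite{G95}, Rivera, Wierstra and Zeinalian showed that the simplicial coalgebra of chains determines spaces with arbitrary fundamental group, again rationally and one prime at a time \cite{RWZ20}.

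Over the integers, the $E_\infty$-algebra of cochains determines nilpotent spaces of finite type, but the cochain functor is not full \cite{M06}. To\"en found the same defect for cosimplicial commutative rings \cite{T20}. The known repairs add structure which is not multilinear. Yuan trivializes a Frobenius action \cite{Y23}. Horel, Antieau, and Kubrak, Shuklin and Zakharov use binomial operations \cite{Ho22}, \cite{An23}, \cite{KSZ23}, which entered the subject with Ekedahl \cite{E02}. Blomquist and Harper use a comonad built from spaces \cite{BH19}, and Stelzer uses pointed simplicial coalgebras \cite{St26}.

The introduction of \cite{RWZ20} observes that Yuan's structure lies outside Mandell's framework, in which a space is encoded by abelian groups with operations and relations. It proposes to find out, for each meaning of the word ``algebraic'', how much of homotopy theory can be modeled. The results above leave open whether a better operad, a better ground ring, or a functor unrelated to chains would give a fully faithful integral model for all spaces. We prove that none does.

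\medskip
\noindent\textbf{Main Theorem.} \textit{Let $R$ be a proper subring of $\Q$, for instance $\Z$ or $\Z_{(p)}$, and let $r\geq 1$. The $\infty$-category of countable $r$-connected $R$-local spaces, pointed or unpointed, admits no fully faithful functor, covariant or contravariant, to an algebraic $\infty$-category.}
\medskip

A space is \textit{countable} if its homotopy groups are countable. \textit{Algebraic} $\infty$-categories are defined in section 2. They include the algebras over any colored operad in chain complexes over any ring, or in spectra, considered up to weak equivalence. They also include homotopy coherent coalgebras, bialgebras and algebras over props, derived commutative rings, diagrams of any of these, and all full subcategories. Nothing is assumed about the functor. The theorem applies all the more to any larger class of spaces, such as all pointed connected spaces.

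The proof has four ingredients. Choose a prime $p$ which is not invertible in $R$, and let $W$ be the unramified extension of $\Z_p$ of degree $p$.

1) A space of maps between two algebras carries extra structure. Extending scalars in the target produces versions of it over $\Q_p$, over $W$ and over $W(\overline{\F}_p)$, related by a fracture square and by Frobenius descent. We call this package an \textit{arithmetic space}. An algebraic model would make the space of maps between any two spaces arithmetic, in a natural way.

2) Extending scalars to $W$ would then turn ordinary cohomology into cohomology with coefficients in a finitely generated free $\Z_p$-module $D$, equipped with a Galois action and a product. Descent forces the unit of $D$ to be a trace. The relation $\mathrm{P}^qx=x^p$ in degree $2q$ forces $d^p\equiv d$ modulo $p$ for all $d\in D$.

3) Naturality with respect to the maps $K(\bigoplus_{\mathbb{N}}\Z,n)\to K(\Z,n)$ forces the gluing map of the fracture square to be continuous. This produces a Galois equivariant linear map $c\colon D\to W[1/p]$.

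4) A calculation with Whitehead products shows that $c$ is multiplicative. Its image is therefore a subring of $W$ which reduces into $\F_p$ and contains an element of trace $1$. This is absurd, since the trace from $\F_{p^p}$ to $\F_p$ vanishes on $\F_p$.

Several of the ideas used here are borrowed. The description of mapping spaces by Frobenius fixed points is due, for chains and cochains, to Goerss \cite{G95} and Mandell \cite{M01}, \cite{M06}, and appears over the sphere in \cite{Y23}. The role of the identity $x^p=x$ in $p$-adic homotopy theory goes back to Kriz \cite{K93}. The continuity argument in 3) is a form of Specker's slenderness argument \cite{Sp50}. What is new is that these ideas combine into an obstruction which does not depend on the model. The closest earlier results that we know are the non-fullness theorems of \cite{M06} and \cite{T20}, each of which concerns one particular functor.

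The Main Theorem is the negative half of a classification, whose positive half is due to Quillen and to Bachmann and Burklund.

\medskip
\noindent\textbf{Theorem.} \textit{Let $\Gamma$ be an abelian group. The $\infty$-category of pointed simply connected spaces which are local for $H_*(-;\Gamma)$ is algebraic if and only if $\Gamma$ is a torsion group or a rational vector space.}
\medskip

The method also applies to Grothendieck's schematization problem \cite{Gr83}, in the setting of affine stacks \cite{T06}. To\"en showed that a simply connected space of finite type is a natural retract of the integral points of its affinization \cite{T20}. We show that no choice of affine stacks gives back all countable simply connected spaces exactly.

We note two limits of these results. First, they concern full faithfulness. They do not prevent an algebraic invariant from determining homotopy types, so they do not bear on the conjectures to that effect in \cite{RWZ20}. Second, step 3) uses spaces which are not of finite type, and we make no claim about models restricted to spaces of finite type.

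The paper is organized as follows. Section 2 contains the algebraic preliminaries, and section 3 introduces arithmetic spaces. In section 4 we construct the module $D$ and its product, and in section 5 the map $c$. The Main Theorem is proved in section 6. Section 7 treats homology localizations and schematization.

\section{Algebraic preliminaries}

In this section we fix notation, say what we mean by an algebraic homotopy theory, and recall the linear structure on the homotopy groups of a left exact functor in characteristic zero.

\subsection{Notation}

We work with $\infty$-categories, so limits are homotopy limits. We write $[-,-]$ for pointed homotopy classes, $\tau_{\geq n}$ for the $(n-1)$-connected cover of the base component, and $K_m$ for $K(\Z,m)$. Until the end of section 5 we fix a prime $p$ and a subring $R\subset\Q$ with $1/p\notin R$. The $R$-localization of a simply connected space $Y$ is denoted by $Y_R$. We put
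\[
W=W(\F_{p^p}),\qquad \K=W[1/p],\qquad C=\mathrm{Gal}(\K/\Q_p).
\]
The group $C$ is cyclic of order $p$, generated by the Frobenius $\varphi$.

An abelian group $M$ is \textit{complete} if $\Hom(\Z[1/p],M)=\Ext(\Z[1/p],M)=0$. We use the following standard facts; see \cite[Chapter VI]{BK72}. Complete groups are closed under kernels, cokernels and extensions. They are $\Z_p$-modules in a unique way, and all homomorphisms between them are $\Z_p$-linear. A complete group $M$ is zero if $M/p$ is zero, and is finitely generated over $\Z_p$ if $M/p$ is finite. If $N\subset N'$ has uniquely $p$-divisible quotient, then a homomorphism from $N$ to a complete group extends uniquely to $N'$. We write $\widehat N$ for the $p$-adic completion of $N$.

For $n\geq3$ the mod $p$ homotopy groups of a pointed space $V$ sit in an exact sequence
\begin{equation}\label{uct}
0\to \pi_n(V)/p\to\pi_n(V;\Z/p)\to\pi_{n-1}(V)[p]\to0 .
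\end{equation}
For $n\geq4$ they are abelian groups killed by $p^2$.

\subsection{Algebraic homotopy theories}

\begin{definition}\label{algebraic}
An $\infty$-category is \textit{algebraic} if it is equivalent to a full subcategory of an undercategory $\cB_{A_0/}$, where $\cB$ is one of the following.

(a) The $\infty$-category $\Alg_{\cO}(\cC)$ of algebras over a small colored $\infty$-operad $\cO$ in a presentably symmetric monoidal stable $\infty$-category $\cC$, in the sense of \cite{HA}.

(b) The $\infty$-category of diagrams, of some small shape, of derived commutative rings in the sense of \cite[Section 4.2]{R20}.
\end{definition}

The main examples of $\cC$ are spectra and the derived $\infty$-category of a commutative ring. Algebraic $\infty$-categories are closed under forming diagram categories and undercategories. They are also closed under forming overcategories, since $\cB_{A_0//B}$ is a full subcategory of the arrows of $\cB$ under $A_0\to B$.

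\begin{example}
(1) Let $\cP$ be a colored operad enriched in $\cC$, for instance a dg operad. Let $\cO$ be the colored operad in sets whose algebras are pairs consisting of an operad with the same colors and an algebra over it. Let $A_0$ be the pair formed by $\cP$ and its initial algebra. Then $\cP$-algebras are the full subcategory of $\Alg_\cO(\cC)_{A_0/}$ on which the map of operads is an equivalence. For the comparison with strict algebras over a $\Sigma$-cofibrant operad, localized at weak equivalences, see \cite{Hi15}, \cite{Ha19}.

(2) A homotopy coherent algebra over a prop is a symmetric monoidal functor. These form a full subcategory of the lax symmetric monoidal functors, which are the algebras over a colored operad. So coalgebras, bialgebras and Hopf algebras up to coherent homotopy form algebraic $\infty$-categories. For point-set models of coalgebras see \cite{PRY26}.

(3) Conilpotent dg coassociative coalgebras over a field, localized at the maps whose cobar construction is a quasi-isomorphism, are equivalent to augmented dg algebras \cite{LH03}. So they too form an algebraic $\infty$-category.
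\end{example}

In case (a) we only use two properties of $\cB_{A_0/}$. Limits exist, and limits and equivalences are detected on underlying objects. Moreover, a lax symmetric monoidal functor $L\colon\cC\to\cC$ with a monoidal transformation $\mathrm{id}\to L$ acts on $\cB_{A_0/}$, functorially in $L$. Our results hold for any other formalization of operadic algebras with these properties.

\subsection{Left exact functors in characteristic zero}

Let $\cE$ be the $\infty$-category of $E_\infty$-algebras over $\Q_p$ whose cohomology is finite dimensional and concentrated in nonnegative degrees. A functor is \textit{left exact} if it preserves finite limits. The following is a form of the familiar construction of a homotopy Lie algebra.

\begin{lemma}\label{rational}
Let $\cV$ be a left exact functor from $\cE$ to pointed spaces, let $k$ be $\Q_p$ or $\K$, and let $n\geq2$.

(1) The group $\pi_n\cV(k)$ is a $k$-vector space, naturally in $\cV$. The isomorphism $\pi_n\Omega\cV(k)\cong\pi_{n+1}\cV(k)$ is linear.

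(2) There is a natural $C$-equivariant isomorphism $\K\otimes_{\Q_p}\pi_n\cV(\Q_p)\cong\pi_n\cV(\K)$ extending the map induced by $\Q_p\subset\K$.

(3) Whitehead products in $\cV(k)$, of classes of degree at least $2$, are $k$-bilinear.
\end{lemma}

\begin{proof}
For an augmented $k$-algebra $\Lambda$, let $\overline{\cV}(\Lambda)$ be the fiber of $\cV(\Lambda)\to\cV(k)$. If $Z$ is a finite pointed complex with cochain algebra $k^Z$, left exactness gives $\overline{\cV}(k^Z)\simeq\Map_*(Z,\cV(k))$. We use the following fact from \cite{S77}.
\begin{itemize}
\item[$(*)$] If $Z$ is simply connected, homotopy classes of augmented maps from $k^Z$ to the trivial square-zero extension $k\oplus k[-n]$ correspond to $k$-valued linear functionals on the generators of degree $n$ of the minimal model of $Z$.
\end{itemize}
In particular $\Q^{S^n}\simeq\Q\oplus\Q[-n]$, uniquely up to homotopy and a nonzero rational scalar. Hence $\pi_n\cV(k)=\pi_0\overline{\cV}(k\oplus k[-n])$.

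The functor $M\mapsto\pi_0\overline{\cV}(k\oplus M[-n])$ on finite dimensional $k$-vector spaces preserves products. This gives the vector space structure. Its addition is the usual one by the Eckmann--Hilton argument, since $k\oplus M[-n]$ is the loop object of $k\oplus M[1-n]$, naturally in $M$. The same observation gives the compatibility with $\Omega$. Part (2) follows by applying $\cV$ to the pullback
\[
\Q_p\oplus\K[-n]\simeq\Q_p\times_\K(\K\oplus\K[-n]).
\]

The Whitehead product is induced by a map $k^{S^i\vee S^{i'}}\to k\oplus k[1-i-i']$. The minimal model of $S^i\vee S^{i'}$ has a bigrading in which the generators $x,x'$ of degrees $i,i'$ have weights $(1,0)$ and $(0,1)$. Under $(*)$, the map in question is dual, up to sign, to the generator $z$ with $dz=xx'$, which has weight $(1,1)$. So precomposing it with the scaling of $x,x'$ by $\lambda,\lambda'\in k$ is homotopic to postcomposing it with the scaling by $\lambda\lambda'$. This proves (3).
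\end{proof}

\section{Arithmetic spaces}

In this section we isolate the structure carried by a space of maps between algebras. Afterwards the algebras play no further role.

\subsection{The definition}

For a pointed space $E$ with a pointed action of $\Z$, whose generator we call $\varphi$, put
\[
V_0=E^{h\Z},\qquad V_1=E^{h(p\Z)}.
\]
Then $C=\Z/p$ acts on $V_1$, and $V_1^{hC}\simeq V_0$. If $\pi_nE$ is complete for $n\geq2$, then so are $\pi_nV_0$ and $\pi_nV_1$.

\begin{definition}\label{arithmetic}
An \textit{arithmetic space} $\bV$ consists of the following data.
\begin{enumerate}
\item A pointed space $E$ with an action of $\Z$, such that $\pi_nE$ is complete for $n\geq2$.
\item A left exact functor $\cV$ from $\cE$ to pointed spaces, such that $\cV(\Q_p)\to\cV(\K)^{hC}$ is an equivalence.
\item A $C$-equivariant pointed map $\rho\colon V_1\to\cV(\K)$ which is $\Z_p$-linear on $\pi_n$ for $n\geq2$. It induces a map $\rho_0\colon V_0\to\cV(\Q_p)$.
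\item A pointed map $V'\to\cV(\Q_p)$, where $\pi_nV'$ is uniquely $p$-divisible for $n\geq2$.
\end{enumerate}
The \textit{underlying space} of $\bV$ is $V=V'\times_{\cV(\Q_p)}V_0$. Morphisms of arithmetic spaces are maps of the diagrams formed by these data.
\end{definition}

We write $U_n=\pi_n\cV(\Q_p)$, so that $\pi_n\cV(\K)=\K\otimes_{\Q_p}U_n$. The maps $V\to V_0$ and $V'\to\cV(\Q_p)$ have the same fiber, which we call $J$. The groups $\pi_nJ$ are uniquely $p$-divisible for $n\geq2$.

All the conditions in Definition \ref{arithmetic}, except possibly the linearity of $\rho$, pass to finite limits formed componentwise. By Lemma \ref{rational}, linearity passes to the loop object $\Omega\bV$.

\subsection{Mapping spaces between algebras}

\begin{proposition}\label{maps}
Let $\cA$ be an algebraic $\infty$-category and $f\colon A\to B$ a morphism in $\cA$. Then $\Map_\cA(A,B)$, pointed by $f$, is the underlying space of an arithmetic space which depends functorially on $(A,B,f)$, contravariantly in $A$ and covariantly in $B$.
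\end{proposition}

\begin{proof}
We may assume that $\cA=\cB_{A_0/}$. We first treat case (a) of Definition \ref{algebraic}.

Let $\Sph_p$ be the $p$-complete sphere. Finite \'etale $\Z_p$-algebras lift uniquely to \'etale $E_\infty$-algebras over $\Sph_p$ \cite[Theorem 7.5.0.6]{HA}. Let $\Sph_W$ be the lift of $W$, and let $\Sph^{\mathrm{nr}}$ be the colimit of the lifts of the rings $W(\F_{p^m})$. The Frobenius gives an action of $\Z$ on $\Sph^{\mathrm{nr}}$. On $\overline{\F}_p$, the maps $\varphi-1$ and $\varphi^p-1$ are surjective, with kernels $\F_p$ and $\F_{p^p}$. Hence
\begin{equation}\label{fixed}
\Sph_p\to(\Sph^{\mathrm{nr}})^{h\Z}\qquad\text{and}\qquad\Sph_W\to(\Sph^{\mathrm{nr}})^{h(p\Z)}
\end{equation}
are equivalences modulo $p$.

The $p$-completion $B\mapsto\widehat B$ is a lax symmetric monoidal functor from $\cC$ to $\Sph_p$-modules in $\cC$. We may therefore form the algebras $B[1/p]$, $k\otimes_{\Sph_p}\widehat B$ for any $E_\infty$-algebra $k$ over $\Sph_p$, and
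\[
B_\infty=(\Sph^{\mathrm{nr}}\otimes_{\Sph_p}\widehat B)^\wedge_p .
\]
They all lie under $B$. Define
\[
E=\Map(A,B_\infty),\qquad \cV(k)=\Map(A,k\otimes_{\Sph_p}\widehat B),\qquad V'=\Map(A,B[1/p]),
\]
with the base points given by $f$.

Fixed points under $\Z$ are a finite limit, so they commute with tensor products and completion. By \eqref{fixed}, $V_0=\Map(A,\widehat B)$ and $V_1=\Map(A,B_1)$, where $B_1=\Sph_W\otimes_{\Sph_p}\widehat B$. Let $\rho$ be induced by $\Sph_W\to\Sph_W[1/p]=\K$. The fracture square
\[
B\simeq B[1/p]\times_{\widehat B[1/p]}\widehat B
\]
identifies the underlying space with $\Map(A,B)$. It remains to check the conditions.

The functor $\cV$ is left exact because tensor products in a stable $\infty$-category preserve finite limits. It satisfies (2) because $\K$ is a free $\Q_p[C]$-module of rank one. For any space $Z$ and any algebra $B'$ we have $\Map(Z,\Map(A,B'))\simeq\Map(A,(B')^Z)$. If the underlying objects of $B'$ are $p$-complete, then $Z\mapsto(B')^Z$ inverts mod $p$ homology equivalences. So $E$ and $V_1$ are local for mod $p$ homology, and their higher homotopy groups are complete \cite{B75}. Similarly, the degree $p$ self-map of $S^n$ induces an equivalence of $B[1/p]^{S^n}$, which gives (4).

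To see that $\rho$ is linear, let $Z$ be the $p$-completion of $S^n$ and let $t\in\Z_p$. Restriction along $S^n\to Z$ shows that
\[
\Sph_p^{Z}\simeq\Sph_p^{S^n}\qquad\text{and}\qquad\Sph_p^Z\otimes_{\Sph_p}B_1\simeq B_1^Z\simeq B_1^{S^n}.
\]
The self-map of $Z$ of degree $t$ thus gives an endomorphism of the augmented algebra $\Sph_p^{S^n}$. It acts on $\pi_nV_1$ and on $\pi_n\cV(\K)$, compatibly with $\rho$. On $\pi_nV_1=[Z,V_1]$ it acts by precomposition with the degree $t$ map, which is multiplication by $t$. On $\pi_n\cV(\K)$ it acts through an endomorphism of $\K\oplus\K[-n]$ inducing $t$ on cohomology. By $(*)$, this is also multiplication by $t$.

In case (b), limits and coproducts of derived rings are computed as limits and tensor products of the underlying complexes, and derived rings over $\Q$ are $E_\infty$-algebras \cite[Section 4.2]{R20}. The same proof applies with $\widehat B=\lim_m B\otimes\Z/p^m$, and with $\Z_p$, $W$ and the maximal unramified extension of $\Z_p$ in place of their spherical lifts.
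\end{proof}

\subsection{Descent}

\begin{lemma}\label{descent}
Let $\bV$ be an arithmetic space, or a finite limit of arithmetic spaces, and let $n\geq4$. If $\pi_n(V;\Z/p)$ is zero, respectively finite, then so is $\pi_n(V_1;\Z/p)$. In the first case $\pi_nV_1=0$.
\end{lemma}

\begin{proof}
The mod $p$ homotopy groups of $J$ vanish in degrees at least $3$, so $\pi_n(V;\Z/p)\cong\pi_n(V_0;\Z/p)$. Put $\Pi_n=\pi_n(E;\Z/p)$, $T=\varphi-1$ and $T'=\varphi^p-1$. There is an exact sequence
\[
0\to\coker(T|\Pi_{n+1})\to\pi_n(V_0;\Z/p)\to\ker(T|\Pi_n)\to0,
\]
and the same sequence with $T'$ and $V_1$ in place of $T$ and $V_0$.

On $\ker T'$ and on $\coker T'$ we have $\varphi^p=1$ and $p^2=0$, so $T$ acts nilpotently. The kernel of $T$ on $\ker T'$ is $\ker T$, and the cokernel of $T$ on $\coker T'$ is $\coker T$. A group with a nilpotent endomorphism is zero, respectively finite, as soon as the kernel or the cokernel of that endomorphism is. This proves the first claim. The second follows from \eqref{uct} and completeness.
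\end{proof}

\subsection{Continuous classes}\label{continuous}

Fix an integer $a\geq4$. We say that $\bV$ is \textit{free} if $M_n=\pi_nV$ is a free $R$-module for all $n\geq a$. We say that it is \textit{finite} if these modules also have finite rank. All degrees in this subsection are greater than $a$.

Let $\bV$ be free. A free $R$-module has no nonzero $p$-divisible subgroup, so the fiber sequence $J\to V\to V_0$ gives exact sequences
\[
0\to M_n\to\pi_nV_0\to\pi_{n-1}J\to0 .
\]
The middle term is complete and the last is uniquely $p$-divisible. Hence $\pi_nV_0=\widehat M_n$ and $\pi_{n-1}J=\widehat M_n/M_n$. The boundary map of $J\to V'\to\cV(\Q_p)$ now gives a natural homomorphism
\[
\psi\colon U_n\to(\widehat M_n/M_n)\otimes\Q ,
\]
such that $\psi\circ\rho_0$ is the projection. The kernel of $\psi$ consists of the classes which have a nonzero integer multiple in the image of $\pi_nV'$. So it is closed under Whitehead products.

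Now let $\bV$ be finite. Then $\rho_0$ extends to a $\Q_p$-linear map $\iota\colon\Q_p\otimes_RM_n\to U_n$, and $\psi\iota$ is reduction modulo $\Q\otimes M_n$. Put
\[
I_n=\{u\in U_n:\psi(tu)=0\text{ for all }t\in\Q_p\}.
\]
This is a $\Q_p$-subspace. The countable group $\Q\otimes M_n$ contains no $\Q_p$-line, so $\iota$ is injective and its image meets $I_n$ trivially. Define
\[
U_n^{c}=\iota(\Q_p\otimes_RM_n)\oplus I_n\subset U_n .
\]

\begin{definition}
A class $x\in\pi_nV_1$ is \textit{continuous} if $\rho(x)\in\K\otimes_{\Q_p}U_n^c$. In that case $c(x)\in\K\otimes_RM_n$ denotes the image of $\rho(x)$ under the projection along $\K\otimes_{\Q_p} I_n$.
\end{definition}

\begin{lemma}\label{character}
Let $\bV$ be finite. The continuous classes form a $C$-stable $\Z_p$-submodule of $\pi_nV_1$, on which $c$ is $\Z_p$-linear and $C$-equivariant. The image in $\pi_nV_1$ of a class $y\in M_n$ is continuous, and $c$ sends it to $1\otimes y$. Continuity and the map $c$ are compatible with morphisms of finite arithmetic spaces and with the isomorphism $\pi_n\Omega V_1\cong\pi_{n+1}V_1$. Finally, if $x$ and $x'$ are continuous, then so is $[x,x']$, and
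\[
c[x,x']=[c(x),c(x')].
\]
\end{lemma}

\begin{proof}
All but the last claim follow from the definitions and Lemma \ref{rational}. Let $u\in I_n$, and let $u'$ belong to $I_{n'}$ or to $\iota(M_{n'})$. For $t\in\Q_p$, both $tu$ and $u'$ lie in $\ker\psi$, hence so does $t[u,u']=[tu,u']$. Thus $[u,u']\in I_{n+n'-1}$, and bilinearity gives $[I_*,U_*^c]\subset I_*$. The map $\iota$ preserves Whitehead products, because it is the linear extension of a homomorphism induced by a map of spaces. So $U_*^c$ is closed under Whitehead products, and the projection along $I_*$ preserves them. Now extend scalars to $\K$.
\end{proof}

\section{The cohomology theory of an arithmetic model}

Fix $r\geq1$ and $a\geq4$. Let $\cT$ be the $\infty$-category of pointed countable $r$-connected spaces, and $\cT_f\subset\cT$ the full subcategory of finite complexes.

\begin{definition}
An \textit{arithmetic model} is a functor $(X,Y)\mapsto\bV(X,Y)$ from $\cT_f^{op}\times\cT$ to arithmetic spaces, together with a natural equivalence
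\[
\tau_{\geq a}V(X,Y)\simeq\tau_{\geq a}\Map_*(X,Y_R).
\]
\end{definition}

Our goal is to prove that arithmetic models do not exist. Throughout this section and the next, we assume that one is given.

We may assume that it is \textit{reduced}, meaning that $\bV(X,*)$ and $\bV(*,Y)$ are trivial. Indeed, replace $\bV(X,Y)$ by the total fiber of the square that it forms with $\bV(X,*)$, $\bV(*,Y)$ and $\bV(*,*)$. This does not change $\tau_{\geq a}V$. Since $*$ is a retract of $X$ and of $Y$, the homotopy groups of each component of the total fiber inject into those of the corresponding component of $\bV(X,Y)$. So $\rho$ remains linear.

We put $b=a+2$ and $G(X,Y)=V_1(X,Y)$.

\subsection{Exactness}

\begin{lemma}\label{exact}
(1) Consider a pushout square in the variable $X$, or a pullback square of spaces, all lying in $\cT$, in the variable $Y$. In the resulting square of values of $G$, the map from the initial vertex to the pullback is an isomorphism on $\pi_n$ for $n\geq b$.

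(2) If $\Map_*(X,Y_R)$ is $m$-connected, then $\pi_nG(X,Y)=0$ for $b\leq n\leq m$.

(3) Let $j>r$ and $n\geq b+2$. The only nonzero homotopy group of $G(S^j,K_{n+j})$ in degrees at least $b$ is
\[
D=\pi_nG(S^j,K_{n+j}),
\]
which is a finitely generated free $\Z_p$-module. Every $C$-invariant element of $D$ has the form $d+\varphi d+\dots+\varphi^{p-1}d$.
\end{lemma}

\begin{proof}
(1) The corresponding square of spaces $\Map_*(X,Y_R)$ is a pullback. So the total fiber of the square of spaces $V(X,Y)$ has no homotopy in degrees at least $a$. By Lemma \ref{descent}, the total fiber of the square of spaces $G(X,Y)$ has no homotopy in degrees at least $a+1$.

(2) This follows from \eqref{uct} and Lemma \ref{descent}.

(3) In degrees greater than $a$, the mod $p$ homotopy of $V(S^j,K_{n+j})$ is $\F_p$, concentrated in degree $n$. By Lemma \ref{descent}, the mod $p$ homotopy of $G(S^j,K_{n+j})$ in those degrees is finite and concentrated in degree $n$. By \eqref{uct} and completeness, the other homotopy groups vanish, $D$ has no $p$-torsion, and $D$ is finitely generated.

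We have $V_0\simeq V_1^{hC}$ and $\tau_{\geq b}V_1\simeq K(D,n)$. Hence $\pi_kV_0\cong H^{n-k}(C;D)$ for $b\leq k\leq n$. Since $\pi_{n-2}V_0=\widehat M_{n-2}=0$, we get $H^2(C;D)=0$. For a cyclic group, this says that every invariant element is a trace.
\end{proof}

\subsection{The coefficient spectrum}

Let $\cH$ be the $\infty$-category of bounded below spectra with finitely generated homotopy groups.

\begin{proposition}\label{spectrum}
There is a connective spectrum $\DD$ with $H\Z\wedge\DD\simeq HD$ and with the following property. Let $P$ be a $(b-1)$-connected pointed space, let $X\in\cT_f$, and let $H\in\cH$ be $r$-connected. Then there is a bijection
\[
[P,G(X,\Omega^\infty H)]\cong[\Sigma^\infty(P\wedge X),H\wedge\DD],
\]
natural in $P$, in $X$ and in the spectrum $H$. For all $j>r$ and $n\geq b$ it identifies $\pi_nG(S^j,K_{n+j})$ with $D$. Up to sign, these identifications are compatible with the canonical maps
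\begin{equation}\label{suspension}
G(S^j,K_m)\to\Omega G(S^j,K_{m+1}),\qquad G(S^{j+1},K_m)\to\Omega G(S^j,K_m).
\end{equation}
\end{proposition}

\begin{proof}
For any $H\in\cH$, put $Y_n=\Omega^\infty\tau_{\geq r+1}\Sigma^nH\in\cT$. Since $G$ is reduced, the maps $Y_n\to\Omega Y_{n+1}$ make the spaces $G(X,Y_n)$ into a prespectrum. Let $\bG(X,H)$ be the associated spectrum. Once $\Sigma^nH$ is $r$-connected, Lemma \ref{exact}(1) shows that the structure maps, and hence the map
\begin{equation}\label{stab}
G(X,Y_n)\to\Omega^\infty\Sigma^n\bG(X,H),
\end{equation}
are isomorphisms on homotopy groups in degrees at least $b$. The same lemma shows that $\bG$ is exact in $H$ and takes finite colimits in $X$ to limits. By Lemma \ref{exact}(2), $\bG(X,H)$ is at least as highly connected as the function spectrum of maps from $X$ to $H$.

The Spanier--Whitehead category of $\cT_f$ is the $\infty$-category of finite spectra. So $\bG$ extends to a functor, exact in each variable, whose first argument is a finite spectrum. Put $\DD=\bG(\Sph,\Sph)$; this spectrum is connective. An exact functor on finite spectra is determined by its value on the sphere. Thus, writing $X^\vee$ for the dual of $X$, we have a natural equivalence
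\[
X^\vee\wedge H\wedge\DD\to\bG(X,H)
\]
for finite $H$. By left Kan extension, it extends to a natural map for all $H\in\cH$. Every such $H$ receives maps from finite spectra with arbitrarily highly connected cofibers. The connectivity estimate then shows that the extended map is an equivalence.

In particular $H\Z\wedge\DD\simeq\bG(\Sph,H\Z)$, which is $HD$ by Lemma \ref{exact}(3). The bijection comes from \eqref{stab} with $n=0$, because $P$ is $(b-1)$-connected. The maps \eqref{suspension} induce the suspension isomorphisms of $\bG$ in its two variables, which gives the last claim.
\end{proof}

In particular, for $m>r$ we have
\begin{equation}\label{cohomology}
[P,G(X,K_m)]\cong\widetilde H^m(P\wedge X;D).
\end{equation}
Since $D$ is torsion free, $H\F_p\wedge\DD\simeq H(D/p)$. An element $d\in D=\pi_0\DD$ and a class $w\colon\Sigma^\infty(P\wedge X)\to H$ define a class $w\otimes d$ with values in $H\wedge\DD$. By naturality, a map of spectra $\theta\colon H\to H'$ acts by
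\begin{equation}\label{stable}
\theta(w\otimes d)=\theta(w)\otimes d .
\end{equation}

\subsection{Cup products and Steenrod operations}

Let $\mu\colon K_m\times K_{m'}\to K_{m+m'}$ represent the cup product, where $m,m'>r$. By Lemma \ref{exact}(1), $\tau_{\geq b}G(X,-)$ preserves products. So $G(X,\mu)$ induces an operation
\[
\star\colon\widetilde H^m(P\wedge X;D)\times\widetilde H^{m'}(P\wedge X;D)\to\widetilde H^{m+m'}(P\wedge X;D),
\]
natural in $P$ and in $X$. It vanishes if either argument is zero, because $\mu$ is null on each factor.

Call a pair $(i,j)$ \textit{admissible} if $i$ and $j$ are even, $i\geq b$ and $j>r$. For integral classes $v\in\widetilde H^i(P)$ and $u\in\widetilde H^j(X)$, write $vu\in\widetilde H^{i+j}(P\wedge X)$ for their external product.

\begin{lemma}\label{product}
For any two admissible pairs $(i,j)$ and $(i',j')$ there is a function $*\colon D\times D\to D$ such that
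\[
(vu\otimes d)\star(v'u'\otimes d')=(vv')(uu')\otimes(d*d')
\]
for all $P$ and $X$, and all classes $v,v'$ on $P$ and $u,u'$ on $X$ of degrees $i,i'$ and $j,j'$.
\end{lemma}

\begin{proof}
Choose CW models for $K_j$ and $K_{j'}$ of finite type, with no cells of positive dimension below $j$ and $j'$ respectively. By naturality we may assume that $P=K_i\times K_{i'}$ and $X=Z\times Z'$, where $Z$ and $Z'$ are large finite skeleta of these models, and that the four classes are the fundamental classes.

The group $\widetilde H^*(P\wedge X;D)$ is a summand of the cohomology of $K_i\times K_{i'}\times Z\times Z'$. The left hand side of the formula restricts to zero when any one of the four factors is replaced by its base point. So it comes from the cohomology of $K_i\wedge K_{i'}\wedge Z\wedge Z'$. In the degree $i+i'+j+j'$ in question, that group is $D$, and its elements are the classes $(vv')(uu')\otimes d''$. The element $d''$ can be read off after restricting to $S^j\times S^{j'}$, so it does not depend on the skeleta.
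\end{proof}

We do not need to know that $*$ is bilinear or independent of the degrees. Fix an admissible pair $(i,j)$. Put $d^{[1]}=d$ and $d^{[k+1]}=d^{[k]}*d$, using the function attached to $(ki,kj)$ and $(i,j)$.

\begin{proposition}\label{fermat}
For every $d\in D$ we have $d^{[p]}\equiv d\pmod{pD}$.
\end{proposition}

\begin{proof}
Let $P=K_i$, let $X$ be a finite skeleton of $K_j$ of dimension greater than $pj$, and let $v,u$ be the fundamental classes. Put $m=i+j$, which is even.

The map $K_m\to K_{pm}$ representing the $p$-th power is built from diagonals and the maps $\mu$. By Lemma \ref{product}, it sends $vu\otimes d$ to $v^pu^p\otimes d^{[p]}$ under \eqref{cohomology}. Its composite with $K_{pm}\to K(\F_p,pm)$ is homotopic to $\Omega^\infty$ of the map of spectra
\[
\Sigma^mH\Z\to\Sigma^mH\F_p\xrightarrow{\ \mathrm P^{m/2}\ }\Sigma^{pm}H\F_p,
\]
where $\mathrm P^{m/2}$ means $\mathrm{Sq}^m$ if $p=2$. By \eqref{stable}, this map sends $vu\otimes d$ to $v^pu^p\otimes d$. Hence
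\[
v^pu^p\otimes(d^{[p]}-d)=0\quad\text{in}\quad\widetilde H^{pm}(P\wedge X;\F_p)\otimes D/p.
\]
The classes $v^p$ and $u^p$ are nonzero modulo $p$, as one sees by pulling back to complex projective spaces. The result follows.
\end{proof}

\section{The character of the coefficient module}

In this section we show that every element of $D$ is continuous, and that the resulting map $c\colon D\to\K$ is multiplicative up to sign.

\subsection{Automatic continuity}

The next lemma, and its use in Proposition \ref{automatic}, are the only places where groups of infinite rank occur.

\begin{lemma}\label{specker}
Let $\theta_N\colon\widehat N\to(\widehat N/N)\otimes\Q$ be homomorphisms which are natural in the countable free abelian group $N$. Then there is $\gamma\in\Q_p$ such that $\theta_\Z\colon\Z_p\to\Q_p/\Q$ is given by $t\mapsto t\gamma$.
\end{lemma}

\begin{proof}
Let $N$ have basis $e_0,e_1,\dots$. The class $\theta_N(\sum p^ie_i)$ is represented by a series $\sum\gamma_ie_i$, where $\gamma_i\in\Q_p$ and $\gamma_i\to0$. Any sequence of integers $(n_i)$ defines a homomorphism $N\to\Z$. Naturality with respect to it gives
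\begin{equation}\label{sum}
\theta_\Z\Big(\sum n_ip^i\Big)=\sum n_i\gamma_i\quad\text{in }\Q_p/\Q .
\end{equation}
Given $\epsilon_i\in\{0,1\}$, take $n_i=p\epsilon_i-\epsilon_{i-1}$, with $\epsilon_{-1}=0$. Then $\sum n_ip^i=0$. So $\sum\epsilon_i\delta_i$ is rational, where $\delta_i=p\gamma_i-\gamma_{i+1}$.

Suppose that infinitely many $\delta_i$ are nonzero. Since $\delta_i\to0$, some subsequence has strictly increasing finite valuations. The sums over its subsets are then pairwise distinct, which gives uncountably many rational numbers. This is impossible, so $\delta_i=0$ for all $i$ greater than or equal to some $i_0$.

Thus $\gamma_i=p^i\gamma$ for some $\gamma\in\Q_p$ and all $i\geq i_0$. By \eqref{sum}, $\theta_\Z(t)=t\gamma$ for $t\in p^{i_0}\Z_p$. Both sides are additive in $t$ and $\Q_p/\Q$ is torsion free, so they agree on $\Z_p$.
\end{proof}

\begin{proposition}\label{automatic}
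Let $j>r$ and $n\geq b$. Every element of $\pi_nG(S^j,K_{n+j})$ is continuous.
\end{proposition}

\begin{proof}
For a countable free abelian group $N$, the arithmetic space $\bV(S^j,K(N,n+j))$ is free, with $M_n=R\otimes N$. So the target of its map $\psi$ is $(\widehat N/N)\otimes\Q$. Put
\[
\Phi(N)=\pi_nG(S^j,K(N,n+j)).
\]
The functor $\Phi$ takes values in complete groups. It is additive by Lemma \ref{exact}(1). Hence an element $x\in\Phi(\Z)$ defines natural homomorphisms $N=\Hom(\Z,N)\to\Phi(N)$. They extend uniquely, and therefore naturally, to homomorphisms $\widehat N\to\Phi(N)$.

Let $\ell\colon\K\to\Q_p$ be a linear functional, and apply Lemma \ref{specker} to the composite
\[
\widehat N\to\Phi(N)\xrightarrow{\ \rho\ }\K\otimes_{\Q_p}U_n\xrightarrow{\ell\otimes1}U_n\xrightarrow{\ \psi\ }(\widehat N/N)\otimes\Q .
\]
Put $u=(\ell\otimes1)\rho(x)$. Since $\rho$ is $\Z_p$-linear, we obtain $\gamma\in\Q_p$ such that $\psi(tu)=t\gamma$ for all $t\in\Z_p$. As $\psi$ is a homomorphism of rational vector spaces, the same holds for all $t\in\Q_p$. Thus $u-\iota(\gamma)\in I_n$, and $u\in U_n^c$. Since $\ell$ was arbitrary, $\rho(x)\in\K\otimes_{\Q_p}U_n^c$.
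\end{proof}

For the arithmetic space $\bV(S^j,K_{n+j})$ we have $M_n=R$. So Propositions \ref{spectrum} and \ref{automatic} give a $\Z_p$-linear map $c_{j,n}\colon D\to\K$. The maps \eqref{suspension} come from morphisms of finite arithmetic spaces, which carry $1\in R$ to $\pm1$. By Lemma \ref{character}, all the maps $c_{j,n}$ agree up to sign.

Let $c=c_{j,n}$ for the pair $(j,n)$ used to define $D$ in Lemma \ref{exact}(3). It is $C$-equivariant. The image $e\in D$ of $1\in M_n$ is $C$-invariant, and $c(e)=1$.

\subsection{Multiplicativity}

\begin{proposition}\label{multiplicative}
For any two admissible pairs $(i,j)$ and $(i',j')$,
\[
c(d*d')=\pm\, c(d)\,c(d'),
\]
with a sign that does not depend on $d$ and $d'$.
\end{proposition}

\begin{proof}
All signs in this proof are independent of $d$ and $d'$. Put $m=i+j$ and $m'=i'+j'$. Let $X=S^j\times S^{j'}$, and let $Y$ be the fiber of $\mu\colon K_m\times K_{m'}\to K_{m+m'}$. The inclusions of the two factors lift to maps $K_m\to Y$ and $K_{m'}\to Y$. We also have the map $K_{m+m'-1}=\Omega K_{m+m'}\to Y$. Combining these with the projections of $X$ to $S^j$ and $S^{j'}$, and with its collapse onto $S^{j+j'}$, we obtain morphisms
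\begin{gather*}
f\colon\bV(S^j,K_m)\to\bV(X,Y),\qquad f'\colon\bV(S^{j'},K_{m'})\to\bV(X,Y),\\
f''\colon\bV(S^{j+j'},K_{m+m'-1})\to\bV(X,Y).
\end{gather*}
Because of the lifts, $\mu$ induces zero on the homotopy groups of the spaces of pointed maps out of $X$. So the long exact sequence of the fibration breaks into short exact sequences. It follows that $\bV(X,Y)$ is finite, and that $f''(1)$ is a nonzero element of the free $R$-module $\pi_{i+i'-1}V(X,Y)$.

We claim that
\begin{equation}\label{whitehead}
[f(d),f'(d')]=\pm f''(d*d')\quad\text{in }\pi_{i+i'-1}G(X,Y).
\end{equation}
Put $G'=G(X,K_m\times K_{m'})$ and $G''=G(X,K_{m+m'})$, and let $F$ be the fiber of $G'\to G''$. By Lemma \ref{exact}(1), $G(X,Y)\to F$ is an isomorphism on homotopy groups in degrees at least $b$.

Let $P=S^i\times S^{i'}$, and let $v,v'$ and $u,u'$ be the generators of the cohomology rings of $P$ and of $X$. The pair of classes $(vu\otimes d,\ v'u'\otimes d')$ defines a map $h\colon P\to G'$. Its restriction to $S^i\vee S^{i'}$ is homotopic to the composite of $f(d)\vee f'(d')$ with $G(X,Y)\to G'$. So the top cell of $P$ defines an element of the relative group $\pi_{i+i'}(G',F)$, whose boundary is $[f(d),f'(d')]$.

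Let $z\in\pi_{i+i'}G''$ be the image of this relative element. The pullback of $z$ along the collapse $P\to S^{i+i'}$ is the composite of $h$ with $G'\to G''$. By Lemma \ref{product}, this is the class $(vv')(uu')\otimes(d*d')$. Pullback along the collapse is injective on the groups \eqref{cohomology}. Hence, up to sign, $z$ is the image of $d*d'\in\pi_{i+i'}G(S^{j+j'},K_{m+m'})$ under the map induced by $X\to S^{j+j'}$. The boundary of $z$ is therefore $\pm f''(d*d')$, which proves \eqref{whitehead}.

The same argument applies to $\Map_*(X,Y_R)$, with ordinary cup products in place of $\star$. It gives
\[
[f(1),f'(1)]=\pm f''(1)\quad\text{in }\pi_{i+i'-1}V(X,Y).
\]
By Proposition \ref{automatic} and Lemma \ref{character}, the classes $f(d)$, $f'(d')$ and $f''(d*d')$ are continuous. Applying $c$ to \eqref{whitehead}, we find
\[
c(d)c(d')\otimes f''(1)=\pm\, c(d*d')\otimes f''(1)\quad\text{in }\K\otimes_R\pi_{i+i'-1}V(X,Y).
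\]
Since $f''(1)\neq0$, the proposition follows.
\end{proof}

\section{Main theorem}

We now combine the two previous sections.

\begin{theorem}\label{nomodel}
Let $R\subset\Q$ be a subring and $p$ a prime with $1/p\notin R$. There is no arithmetic model, for any $r\geq1$ and $a\geq4$.
\end{theorem}

\begin{proof}
Suppose that there is one, and let $S=c(D)\subset\K$. It is a finitely generated $\Z_p$-module, it contains $c(e)=1$, and it is closed under multiplication by Proposition \ref{multiplicative}. So $S$ is a subring of $\K$ which is integral over $\Z_p$, and $S\subset W$.

By Propositions \ref{fermat} and \ref{multiplicative}, there is a fixed sign $\varepsilon$ such that $\lambda^p\equiv\varepsilon\lambda$ modulo $pW$ for all $\lambda\in S$. Taking $\lambda=1$ shows that $\varepsilon\equiv1$ modulo $p$. Hence the reduction of every element of $S$ is fixed by the Frobenius of $W/p=\F_{p^p}$.

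By Lemma \ref{exact}(3), $e=d+\varphi d+\dots+\varphi^{p-1}d$ for some $d\in D$. Put $\lambda=c(d)$. Since $c$ is equivariant,
\[
1=\lambda+\varphi\lambda+\dots+\varphi^{p-1}\lambda\equiv p\lambda\equiv0\pmod{pW}.
\]
This is a contradiction.
\end{proof}

The following statement contains the Main Theorem.

\begin{theorem}\label{main}
Let $R$ be a proper subring of $\Q$, let $r\geq1$, and let $\cA$ be an algebraic $\infty$-category. Let $F$ be a covariant or contravariant functor from pointed countable $r$-connected $R$-local spaces to $\cA$. Then there are arbitrarily large $n$ for which the map induced by $F$ on some mapping space fails to be an isomorphism on $\pi_n$, based at the constant map. In particular, $F$ is not fully faithful. There is no fully faithful functor from the unpointed spaces of this kind to $\cA$ either.
\end{theorem}

\begin{proof}
Choose a prime $p$ which is not invertible in $R$. Suppose that, for some $a\geq4$, the functor $F$ induces isomorphisms on $\pi_n$ of all mapping spaces for $n\geq a$. If $F$ is covariant, it gives natural maps
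\[
\Map_*(X,Y_R)\simeq\Map_*(X_R,Y_R)\to\Map_\cA(F(X_R),F(Y_R))
\]
for $X\in\cT_f$ and $Y\in\cT$. The constant maps provide natural base points, and the displayed maps are equivalences after applying $\tau_{\geq a}$. By Proposition \ref{maps}, the targets underlie an arithmetic model. This contradicts Theorem \ref{nomodel}. If $F$ is contravariant, use $\Map_\cA(F(Y_R),F(X_R))$ instead.

A fully faithful functor $F$ on unpointed spaces would induce one from pointed spaces to $\cA_{F(*)/}$, or to $\cA_{/F(*)}$ in the contravariant case. Both are algebraic.
\end{proof}

For the functors that occur in practice, the failure is visible in the homotopy category.

\begin{corollary}\label{hocat}
In the situation of Theorem \ref{main}, suppose that $F$ preserves finite colimits or, in the contravariant case, takes finite colimits to limits. Then $F$ is not fully faithful on homotopy categories.
\end{corollary}

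\begin{proof}
In the covariant case, $\Map_\cA(F(\Sigma^nX),F(Y))\simeq\Omega^n\Map_\cA(F(X),F(Y))$. So if $F$ is bijective on $\pi_0$ of all mapping spaces, it is bijective on every $\pi_n$. This contradicts Theorem \ref{main}. The contravariant case is the same.
\end{proof}

Corollary \ref{hocat} applies, for instance, to the augmented $E_\infty$-algebra of cochains and to the coaugmented $E_\infty$-coalgebra of chains, with coefficients in any commutative ring or $E_\infty$-ring spectrum.

\begin{remark}
One can see why the known algebraic homotopy theories escape the obstruction. For rational spaces there is no prime $p$ to work with. For $p$-complete spaces the group $\widehat M_n/M_n$ vanishes, so the gluing map produces no character. Spectra have no relation between Steenrod operations and $p$-th powers. Binomial structures and trivializations of the Frobenius do not survive extension of scalars from $\Z_p$ to $W$, so the proof of Proposition \ref{maps} does not apply to them.
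\end{remark}

\section{Homology localizations and schematization}

In this section we prove the two remaining results stated in the introduction.

\begin{theorem}
Let $\Gamma$ be an abelian group. The $\infty$-category of pointed simply connected spaces which are local for $H_*(-;\Gamma)$ is algebraic if and only if $\Gamma$ is a torsion group or a rational vector space.
\end{theorem}

\begin{proof}
Let $\Sigma$ be the set of primes $p$ for which $\Gamma$ is not uniquely $p$-divisible. By \cite{B74}, \cite{B75}, the localization at $H_*(-;\Gamma)$ is the one for $\bigoplus_{p\in\Sigma}\Z/p$ if $\Gamma$ is torsion, and the one for $\Z_{(\Sigma)}$ otherwise.

Suppose that $\Gamma$ is not torsion. If $\Sigma$ is nonempty, then $\Z_{(\Sigma)}$ is a proper subring of $\Q$, and Theorem \ref{main} shows that the $\infty$-category is not algebraic. If $\Sigma$ is empty, then $\Gamma$ is a rational vector space. In this case Quillen's theorem \cite{Q69} identifies the $\infty$-category with that of positively graded dg Lie algebras over $\Q$.

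Suppose that $\Gamma$ is torsion. A simply connected local space is the product of its $p$-completions for $p\in\Sigma$. So the $\infty$-category is the product of those of pointed simply connected $p$-complete spaces. By \cite{BB24}, chains with coefficients in $\overline{\F}_p$ embed nilpotent $p$-complete spaces fully faithfully in $E_\infty$-coalgebras over $\overline{\F}_p$. The product therefore embeds in the coaugmented $E_\infty$-coalgebras in the product of the derived $\infty$-categories of the fields $\overline{\F}_p$. This $\infty$-category is algebraic.
\end{proof}

Recall from \cite{T06} that affine stacks over $\Z$ are dual to cosimplicial commutative rings. The stack corresponding to $A$ has $\Map(A,\Z)$ as its space of integral points.

\begin{theorem}
There is no functor $Z\mapsto\mathfrak X_Z$ from pointed countable simply connected spaces to affine stacks over $\Z$ with a natural equivalence $Z\simeq\mathfrak X_Z(\Z)$.
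\end{theorem}

\begin{proof}
Let $A$ be a cosimplicial commutative ring with a map to $\Z$. Limits of cosimplicial rings are computed on underlying complexes. Over $\Q$, cosimplicial rings are equivalent to $E_\infty$-algebras with cohomology in nonnegative degrees. So the proof of Proposition \ref{maps} applies to $\Map(A,\Z)$, with
\[
E=\Map(A,W(\overline{\F}_p)),\qquad\cV(k)=\Map(A,k),\qquad V'=\Map(A,\Z[1/p]).
\]
Thus the integral points of a pointed affine stack underlie an arithmetic space, functorially in the stack.

Suppose that a functor as in the statement exists. Take $r=1$ and $R=\Z$. For $X\in\cT_f$ and $Y\in\cT$, the space $Z=\tau_{\geq2}\Map_*(X,Y)$ is countable and simply connected. Its base point makes $\mathfrak X_Z$ a pointed stack. The arithmetic spaces attached to these stacks form an arithmetic model, which contradicts Theorem \ref{nomodel}.
\end{proof}

\end{document}
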